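\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\VV}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newtheorem{Th}{Theorem}[section]
\newtheorem{prop}[Th]{Proposition}
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[Th]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Ma\~n\'e's conjecture in the $C^3$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Aubry sets of Lagrangians of the form
$$L(x,v)+V(x),$$
where $L$ is a smooth Tonelli Lagrangian on a closed manifold of any dimension.
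We prove that for $V$ in an open and dense subset of $C^3$, the Aubry set is a
single hyperbolic periodic orbit or equilibrium. It follows that for such
potentials the solutions of the discounted Hamilton--Jacobi equation converge at
a linear rate.
\end{abstract}
\maketitle

\section*{Introduction}

Much of what is known about the critical equation $H(x,D_xu)=c_H$ is expressed
through the Aubry set and the Mather measures. They single out the limit of the
discounted solutions \cite{DFIZ}. When the discount is allowed to vanish in some
places, they say where it must not \cite{Z,CFZZ}. They also govern the speed of
convergence, which may be arbitrarily slow, but is linear if the Aubry set is one
hyperbolic closed orbit \cite{Ni}. To use such statements one has to know what
these objects look like for a typical Hamiltonian.

Ma\~n\'e proved that, after adding a generic potential, there is only one Mather
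measure. He conjectured that it is carried by a periodic orbit or an equilibrium
\cite{M96,M97}. Such an orbit is generically hyperbolic \cite{CI}, so the problem
is to produce it. Figalli and Rifford did so with $C^1$ small potentials, and
with $C^2$ small ones when a sufficiently regular subsolution exists \cite{FR}.
On surfaces and in the $C^2$ topology, generic hyperbolicity of the Aubry set was
obtained in \cite{CFR} and the conjecture in \cite{Co24}. Very recently Du, Su
and Thieullen proved the $C^2$ conjecture in every dimension \cite{DST}. This is
the closest result to ours.

The $C^2$ topology is the natural limit of closing arguments. Closing a gap of
size $\delta$ costs an action of order $\delta^2$, and up to a constant this is
the height that a $C^2$ small potential can reach at scale $\delta$. A $C^3$
small potential only reaches $\delta^3$, so that a whole power of $\delta$ is
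missing. For the Hamiltonian vector field, this is the difference between $C^1$
and $C^2$ perturbations.

In this paper we prove the conjecture in the $C^3$ topology, in every dimension.
The $C^\infty$ topology of the original conjecture is not reached. Instead of
closing a given orbit, we select the potential by a variational principle and
show that the selected Mather measure is forced to charge a closed orbit. The
main difficulty is to obtain hyperbolicity, and two mechanisms are used.

The first one starts from the remark that a minimum of a function of one variable
is nondegenerate if the fourth derivative is negative there. Lemma \ref{criterion}
is a version of this for orbits of any length, with a derivative of order slightly
above $3$. Proposition \ref{wells} produces a small potential for which this
derivative is very negative wherever its own Mather measure has transversal
dimension below one. This works if some closed curve is both short and cheap. If
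there is no such curve, then orbits are slow to return, so they see independent
values of a random potential. That potential pins them (Proposition
\ref{pinning}). The ranges of the two mechanisms overlap at regularity $3$.

Several ideas come from elsewhere. The selection is in the spirit of Ekeland's
principle \cite{Ek}. Interactions that behave like $-|x|^\vartheta$, $\vartheta>2$,
are known to concentrate their minimizers \cite{BCLR,CFP}. The pinning estimate
follows the Imry--Ma heuristics \cite{IM}, and hyperbolicity of randomly forced
minimizers goes back to \cite{EKMS}. Splitting a pseudo-orbit at a close return
is a device of \cite{Co16}.

\subsection*{Organization of the paper}
Section \ref{setting} contains the hypotheses and the main theorem.

In Section \ref{wk} we recall what we need from weak KAM theory and set up an
argument by contradiction.

In Section \ref{sec:stable} we construct potentials whose Mather measure is a
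quantitatively strict minimizer.

Section \ref{sec:stiff} deals with the second variation of the action and with
the first mechanism.

In Section \ref{sec:closed} we show that a lower bound on the second variation,
valid for half of the orbits of one duration, already yields a closed orbit.

In Section \ref{sec:proof} we establish this lower bound and conclude.

Finally, Section \ref{sec:disc} returns to the discounted equations.

\section{Setting and main result}\label{setting}

Let $M$ be a closed connected smooth manifold of dimension $d$. We embed it in
some $\R^N$ and give it the induced metric. We write $|\cdot|$ for the Euclidean
norm, $B(x,\rho)$ for Euclidean balls and $B^\rho$ for the $\rho$-neighborhood of
a set $B$.

Let $L:TM\to\R$ be a smooth Tonelli Lagrangian:
\begin{itemize}
\item[(L1)] (Convexity) $\partial^2_{v}L(x,v)$ is everywhere positive definite.
\item[(L2)] (Superlinearity) $L(x,v)/|v|\to+\infty$ as $|v|\to+\infty$.
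\end{itemize}
We denote its Hamiltonian by $H$. A \emph{closed orbit} is a periodic orbit or an
equilibrium of the Euler--Lagrange flow. Hyperbolicity of a periodic orbit is
meant in its energy level. We set
$$\OO=\{V\in C^2(M):\text{ the Aubry set of $L+V$ is a single hyperbolic closed orbit}\}$$
and fix once and for all
$$\eta=10^{-3},\qquad p=3+\eta,\qquad k=3+2\eta .$$

\begin{Th}\label{main}
The set $\OO\cap C^3(M)$ is open and dense in $C^3(M)$. Moreover, $\OO$ contains
smooth potentials of arbitrarily small $C^{3,\eta/2}$ norm.
\end{Th}

Subtracting a closed $1$-form from $L$ gives the same statement in any prescribed
cohomology class.

\section{Classical weak KAM theory}\label{wk}

\subsection{Known facts}
A probability measure $\mu$ on $TM$ with finite first moment is \emph{closed} if
$\int D_xf(v)\,d\mu=0$ for all $f\in C^1(M)$. We use the same letter for its
projection to $M$. For $V\in C^2(M)$, the critical value is given by
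$$-c(V)=\min_{\mu\text{ closed}}\int(L+V)\,d\mu .$$
The minimizers are the Mather measures. They are invariant and lie in the energy
level $c(V)$, see \cite{M96,CIb}. The closure of the union of their supports,
projected to $M$, is denoted by $\MM_V$.

By \cite{B}, there is $u_V\in C^{1,1}(M)$ with $H(x,D_xu_V)-V(x)\le c(V)$. It is
obtained by applying the two Lax--Oleinik semigroups for short times, and this
construction bounds its $C^{1,1}$ norm uniformly for $V$ in a compact subset of
$C^2(M)$. Put
$$\LL_V(x,v)=L(x,v)+V(x)+c(V)-D_xu_V(v),\qquad X_V(x)=\partial_pH(x,D_xu_V).$$
The vector field $X_V$ is Lipschitz. By the Fenchel inequality $\LL_V\ge0$, and
\begin{equation}\label{fenchel}
\LL_V(x,v)\ge c|v-X_V(x)|^2\quad\text{for bounded $v$.}
\end{equation}
Thus $\MM_V$ and the Mather measures are invariant under the flow of $X_V$. Its
trajectories in $\MM_V$ will be called \emph{$V$-orbits}. The \emph{cost} of a
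curve $x$ and that of a closed measure $\mu$ are
$$S_V(x)=\int\LL_V(x,\dot x)\,dt\ge0,\qquad e_V(\mu)=\int\LL_V\,d\mu\ge0 .$$
The $V$-orbits have cost zero, and $|e_V-e_{V'}|\le2\|V-V'\|_\infty$.

We will use that $\OO$ is open in $C^2(M)$, see \cite[Theorem 1.1]{DST}. The next
lemma is also standard, see \cite{CI}.

\begin{lemma}\label{last}
If $V\in C^3(M)$ and $\MM_V$ contains a closed orbit, then there is $f\in C^4(M)$
such that $V+\eps f\in\OO$ for all $\eps>0$.
\end{lemma}

\begin{proof}
The orbit projects to a point or to an embedded $C^4$ curve. Take $f\ge0$
vanishing exactly there, with positive definite normal Hessian. The critical
value is unchanged and $u_V$ is now strict off the orbit, which is therefore the
Aubry set. The second variation of the action is at least $c\eps\int|z|^2$, where
$z$ is the normal part of the variation. If the orbit were not hyperbolic, it
would carry a Jacobi field with nonzero almost periodic normal part. Slow cutoffs
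of this field have second variation $o(\int|z|^2)$, by the identity \eqref{ims}
below. This is a contradiction.
\end{proof}

\subsection{The standing assumption}
Let $\eps_0>0$ and $\VV=\{V:\|V\|_{C^{3,\eta/2}}\le\eps_0\}$. Until the end of
Section \ref{sec:proof} we assume, aiming at a contradiction, that
\begin{equation}\label{H}
\text{for no $V\in\VV$ does $\MM_V$ contain a closed orbit.}\tag{H}
\end{equation}
Then $c(0)>\max_x(-L(x,0))$, since otherwise an equilibrium would be minimizing.
Reducing $\eps_0$, we get $v_0>0$ such that all $V$-orbits, $V\in\VV$, have speed
in $[v_0,1/v_0]$. Their acceleration is bounded.

From now on $C$ and $c$ are positive constants that may change from line to line
and are uniform in $V\in\VV$. The exponents $C_1,C_2,C_3$ depend only on $d$. All
scales $R,\rho,\delta,\dots$ are assumed small. Curves are Lipschitz, with speed
at most $2/v_0$, and $\int_xg$ stands for $\int g(x(t))\,dt$.

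Fix a small time $t_*>0$. A \emph{cycle} is a closed curve of duration $T\ge t_*$.
Its normalized occupation measure $\mu$ is closed, and $Te_V(\mu)$ is the cost of
the cycle. If $q$ is on the cycle, then $\mu(B(q,\rho))\ge c\rho/T$.

\begin{lemma}\label{closing}
Let $x$ be a curve on $[t-t_*,t+t_*]$ and $|y-x(t)|\le\delta$. There is a curve
with the same endpoints, within $C\delta$ of $x$ in Lipschitz norm, that passes
through $y$ at time $t$ and costs at most $2S_V(x)+C\delta^2$.
\end{lemma}

\begin{proof}
In a chart, let $x^\pm=x\pm\phi\,(y-x(t))$, where $\phi$ is a bump function with
$\phi(t)=1$. As $L+V$ is $C^2$ and the endpoints are fixed,
$S_V(x^+)+S_V(x^-)\le2S_V(x)+C\delta^2$. Finally $S_V(x^-)\ge0$.
\end{proof}

A \emph{$\delta$-return} of a curve $x$ is a pair of times with $t-s\ge t_*$ and
$|x(t)-x(s)|\le\delta$. By the lemma, a modification of $x|_{[s,t]}$ of size
$C\delta$ on $[t-t_*,t]$ turns it into a cycle of cost at most
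$3S_V(x|_{[s,t+t_*]})+C\delta^2$.

\section{Stable potentials}\label{sec:stable}

\begin{df}
Let $V\in\VV$ and let $\nu$ be a Mather measure of $L+V$. The pair $(V,\nu)$ is
\emph{$R$-stable} if the following holds for all closed $\mu$ and all $\rho\le R$.
\begin{itemize}
\item[(S1)] For every Borel set $B\subset M$, both $\mu(B)-2\nu(B^{2\rho})$ and
$\nu(B)-2\mu(B^{2\rho})$ are at most $C\rho^{-k}e_V(\mu)+O(\rho^\infty)$.
\item[(S2)] If $|g|\le1$ and $\|g\|_{C^2}\le\rho^{-2}$, then
$|\int g\,d(\mu-\nu)|\le C\rho^{-k/2}\sqrt{e_V(\mu)}$.
\end{itemize}
Here $O(\rho^\infty)$ is a fixed function that decays faster than any power of
$\rho$. This function and the constants are those given by the next proof.
\end{df}

\begin{prop}\label{select}
Let $R$ be a small power of $2$, let $V_0\in\VV$, and let $\mathcal U$ be a family
of smooth functions that is compact for the sup norm. There are a closed measure
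$\nu$, a minimizer $U$ of $\int U\,d\nu$ over $\mathcal U$, and functions $V_\rho$
indexed by the powers $\rho\le R$ of $2$, such that
$$\|V_\rho\|_{C^l}\le C\rho^{k-l}\log^2\rho\qquad(0\le l\le4),$$
and such that, with $V=V_0+U+\sum V_\rho$, the pair $(V,\nu)$ is $R$-stable provided
$V\in\VV$.
\end{prop}

\begin{proof}
Fix a smooth even $\varphi\ge0$ on $\R^N$, supported in $B(0,1)$, with
$\varphi\ge1$ on $B(0,1/2)$. Let $d_\rho y=\rho^{-N}dy$ and
$$\mu_\rho(y)=e^{-\log^2\rho}+\int\varphi\Big(\frac{x-y}\rho\Big)d\mu(x),\qquad
\Phi(\mu)=-\sum_{\rho\le R}\rho^k\int_{M^\rho}\mu_\rho\log\mu_\rho\,d_\rho y .$$
The function $\Phi$ is continuous. By superlinearity,
$\int(L+V_0+U)\,d\mu+\Phi(\mu)$ has a minimizer $(\nu,U)$ among closed measures and
elements of $\mathcal U$. Set
$$V_\rho(x)=-\rho^k\int_{M^\rho}(1+\log\nu_\rho(y))\,\varphi\Big(\frac{x-y}\rho\Big)d_\rho y .$$
The bounds on $V_\rho$ are clear. Since $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$,
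minimality gives, for all closed $\mu$,
\begin{equation}\label{hell}
\int(L+V)\,d(\mu-\nu)\ge\sum_{\rho\le R}\rho^k\int_{M^\rho}
(\sqrt{\mu_\rho}-\sqrt{\nu_\rho})^2d_\rho y .
\end{equation}
So $\nu$ is a Mather measure and the left-hand side is $e_V(\mu)$.

It is enough to check (S1) and (S2) when $\rho$ is a power of $2$. For (S1),
integrate over $B^\rho$ the inequality $a\le2b+2(\sqrt a-\sqrt b)^2$ with
$\{a,b\}=\{\mu_\rho,\nu_\rho\}$. For (S2), the Cauchy--Schwarz inequality and
\eqref{hell} give
$$\int|\mu_{\rho'}-\nu_{\rho'}|\,d_{\rho'}y\le C\rho'^{-k/2}\sqrt{e_V(\mu)}.$$
Extend $g$ to $\R^N$ with comparable bounds. As $\hat\varphi$ does not vanish near
$0$, a Littlewood--Paley decomposition gives
$g(x)=\sum_{\rho'\le\rho}\int g_{\rho'}(y)\varphi((x-y)/\rho')\,d_{\rho'}y$ with
$|g_{\rho'}|\le C(\rho'/\rho)^2$. We conclude by summing, since $k<4$.
\end{proof}

We draw two consequences of stability. Let $C_1=(d+3)^2$.

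\begin{lemma}\label{recur}
Let $(V,\nu)$ be $R$-stable and $\delta,\rho\le R$.
\begin{enumerate}
\item If $V'\in\VV$ and $\|V'-V\|_\infty\le\delta^{C_1}$, then
$|\dot x-X_V(x)|\le C\delta^{2/3}$ along all $V'$-orbits.
\item For all $q\in\MM_V$ we have $\nu(B(q,\rho))\ge\rho^{4C_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $q_0$ with $\nu(B(q_0,\delta))\ge c\delta^d$. By the pigeonhole principle, a
piece of $V'$-orbit of duration $n=C\delta^{-d(d+3)}$ has a $\delta^{d+3}$-return.
The measure $\mu$ of the resulting cycle has $e_V(\mu)\le C\delta^{2d+6}$. By (S1)
it charges $B(q_0,3\delta)$. So every piece of duration $n$ meets $B(q_0,4\delta)$.

Closing between a visit in the past and one in the future, we see that every
piece of $V'$-orbit of duration $1$ is part of a cycle of duration
$T\le2n+3\le\delta^{-C_1}$. Its cost for $V$ is at most
$C\delta^2+2T\delta^{C_1}\le C\delta^2$. Item (1) follows from \eqref{fenchel},
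because $\dot x-X_V(x)$ is Lipschitz in time.

For (2), take $V'=V$, $\delta=\rho^3$ and such a cycle through $q$. Then (S1) gives
$c\rho/T\le2\nu(B(q,\rho))+C\rho^{6-k}/T+O(\rho^\infty)$, which is enough.
\end{proof}

\begin{lemma}\label{bubble}
Let $(V,\nu)$ be $R$-stable and $\rho\le R$. Let $x,y$ be random curves with the
same endpoints, with durations in $[1,n]$ and costs at most $\Delta$. Assume that
the initial point and the final point have the same law. Then, outside an event
of probability at most $C\rho^{-d-3}\sqrt{n\Delta}$, one of the two curves lies in
the $3\rho$-neighborhood of the other.
\end{lemma}

\begin{proof}
Let $q$ run through a $\rho/2$-dense set of $C\rho^{-d}$ points. Let $E_q$ be the
event that $x$ lasts no longer than $y$, that $x$ meets $B(q,\rho/2)$, and that $y$
misses $B(q,2\rho)$. By symmetry it is enough to show that
$\mathbb P(E_q)\le C\rho^{-3}\sqrt{n\Delta}$.

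Take a cutoff $g\ge0$ equal to $1$ on $B(q,\rho)$ and supported in $B(q,2\rho)$, and
let $\bar g=g-\int g\,d\nu$. On $E_q$ we have $\int_x\bar g-\int_y\bar g\ge c\rho$.
Let $x'$ be $y$ on $E_q$ and $x$ elsewhere. The expected occupation measures of
$x$ and $x'$ are multiples of closed measures and have mass at most $n$. By (S2),
$$c\rho\,\mathbb P(E_q)\le\Big|\E\int_x\bar g\Big|+\Big|\E\int_{x'}\bar g\Big|
\le C\rho^{-k/2}\sqrt{n\Delta}.\qedhere$$
\end{proof}

\section{Stiff orbits}\label{sec:stiff}

\subsection{The second variation}
Let $V\in\VV$ and let $x:[0,n]\to M$ be a piece of $V$-orbit, $n\ge4$. We identify
the normal spaces $\dot x^\perp\subset T_xM$ with $\R^{d-1}$ by an orthonormal frame
with bounded derivative. A \emph{field} is a pair $Z=(z,\sigma)$, where $z$ is a
Lipschitz normal vector field and $\sigma$ is a bounded function. For small $Z$, let
$x_Z$ be the curve $t\mapsto\exp_{x(t)}z(t)$, run with the time element
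$(1+\sigma)dt$. Its action for $L+V+c(V)$ has the form
$\int_0^nF(t,z,\dot z,\sigma)\,dt$, where $F$ is uniformly $C^3$ in its last three
variables.

Let $Q$ be the second derivative of this action at $Z=0$. If $\chi$ is a Lipschitz
function, expanding both sides gives
\begin{equation}\label{ims}
Q(\chi Z)=Q(Z,\chi^2Z)+\int\dot\chi^2\,\partial^2_{\dot z}F(t,0)(z,z)\,dt .
\end{equation}

\begin{df}
A nonzero field is \emph{tame} if $z(0)=z(n)=0$ and there is a Lipschitz function
$w$ with
$$|z|+|\dot z|+|\sigma|\le w,\qquad|\dot w|\le C_0w,\qquad
\|w\|_{L^q}\le C_0\|z\|_{L^q}\quad(q=2,p).$$
The piece $x$ is \emph{$\lambda$-stiff} if $Q(Z)\ge\lambda\|z\|_{L^2}^2$ for all tame
$Z$.
\end{df}

The constant $C_0$ is fixed in the next proof. Note that
$\|w\|_\infty\le C\|z\|_{L^q}$ for $q=2,p$.

\begin{lemma}\label{contract}
Let $x$ be $\lambda$-stiff, $\lambda\le1$. If $x_Z$ is also a piece of $V$-orbit and
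$\|z\|_\infty\le c\lambda$, then
$$|z(n/2)|\le C\sqrt n\,e^{-cn\sqrt\lambda}\|z\|_\infty .$$
\end{lemma}

\begin{proof}
Both curves are trajectories of the Lipschitz field $X_V$, so
\begin{equation}\label{lip}
|\dot z|+|\sigma|\le C|z| .
\end{equation}
We use the Agmon weight $\chi(t)=e^{\beta\min(t,n-t)}-1$, where
$\beta=c\sqrt\lambda$. Both $0$ and $Z$ are critical points of the action with fixed
endpoints and free time. Hence
$|Q(Z,\chi^2Z)|\le C\|z\|_\infty\int(\chi+1)^2|z|^2$, and \eqref{ims} gives
$$Q(\chi Z)\le C(\beta^2+\|z\|_\infty)\int(\chi+1)^2|z|^2 .$$
Suppose that $\|\chi z\|_{L^q}>\|z\|_{L^q}$ for both $q=2$ and $q=p$. Then $\chi Z$
is tame, with $w=C(\chi+1)|z|$ and a suitable $C_0$. If $c$ is small, the last
inequality contradicts stiffness. So for one of these $q$,
$$\chi(n/2)|z(n/2)|\le C\|\chi z\|_{L^q}\le C\|z\|_{L^q}\le C\sqrt n\,\|z\|_\infty,$$
where the first inequality comes from \eqref{lip}.
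\end{proof}

\subsection{A criterion for stiffness}
For a function $g$ of one variable, let
$$\RR g(s)=g(s)+g(-s)-2g(0)-s^2g''(0).$$
For $f\in C^2(M)$, $\xi\in T_xM$ and $\tau>0$, let $f_{x,\xi}(s)=f(\exp_xs\xi)$ and
$$D_\tau f(x,\xi)=\int_\tau^\infty\RR f_{x,\xi}(s)\,\frac{ds}{s^{p+1}} .$$
This is a truncated directional derivative of order $p$. It satisfies
$D_\tau f(x,\xi)=|\xi|^pD_{\tau|\xi|}f(x,\xi/|\xi|)$. We write $Df\le K$ if
$D_\tau f(x,\xi)\le K$ for all $\tau$, all $x$ and all unit $\xi$. Splitting the
integral at any $\rho>0$, we get for unit $\xi$
\begin{equation}\label{easy}
|D_\tau f|\le C\big(\rho^{2-p}\|f\|_{C^2}+\rho^{4-p}\|f\|_{C^4}\big).
\end{equation}

\begin{df}
A point $x\in\MM_V$ is \emph{$\gamma$-good} if $D_\tau V(x,\xi)\le-K_0$ for all
$\tau\le\gamma$ and all unit vectors $\xi\perp X_V(x)$. The large constant $K_0$ is
fixed in the next proof.
\end{df}

\begin{lemma}\label{criterion}
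A piece of $V$-orbit of duration $n$ whose points are all $\gamma$-good is
$\gamma^{p-2}n^{2/p-1}$-stiff.
\end{lemma}

\begin{proof}
Let $Z$ be tame and $s>0$. Take a cutoff $\phi$ equal to $1$ on $[0,c]$ and to $0$
on $[2c,\infty)$, and set $Z_s=s\phi(sw)Z$. As $|\dot w|\le C_0w$, this field and the
derivative of its first component are uniformly small. The curves $x_{\pm Z_s}$
have the endpoints of $x$ and nonnegative cost. We claim that this gives
\begin{equation}\label{sym}
0\le s^2Q(Z)+\int_0^n\RR V_{x(t),z(t)}(s)\,dt+C\int_0^n\min\{(sw)^4,(sw)^2\}\,dt .
\end{equation}
Indeed, compare $F(Z_s)+F(-Z_s)-2F(0)$ with the integrand on the right. At times
when $sw\ge c$, all terms are $O((sw)^2)$. At the other times $Z_s=sZ$. There the
smooth part $L+c(V)$ contributes its quadratic term and $O((sw)^4)$, as odd terms
cancel. With $g=V_{x,z}$, the potential contributes
$$(1+s\sigma)g(s)+(1-s\sigma)g(-s)-2g(0)
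=s^2\big(g''(0)+2\sigma g'(0)\big)+\RR g(s)+O((sw)^4),$$
since $V$ is bounded in $C^3$. This proves \eqref{sym}.

Now integrate \eqref{sym} against $s^{-p-1}ds$ over $[\tau,\infty)$, with
$\tau=\gamma/\|z\|_\infty$. Since $2<p<4$, we obtain for $K_0$ large
$$\frac{\tau^{2-p}}{p-2}\,Q(Z)\ge K_0\|z\|_{L^p}^p-C\|w\|_{L^p}^p
\ge\frac{K_0}2\|z\|_{L^p}^p .$$
As $\|z\|_\infty\le C\|z\|_{L^p}$, this yields
$Q(Z)\ge\gamma^{p-2}\|z\|_{L^p}^2$, again for $K_0$ large. H\"older's inequality
concludes.
\end{proof}

\subsection{A potential with good points}
We need one computation. Let $\vartheta=2+2\eta$, so that $p-\vartheta=1-\eta$.

\begin{lemma}\label{oned}
If $g(s)=|h+bs|^\vartheta$ with $|b|\le1$, then for all $\tau>0$
$$\int_\tau^\infty\RR g(s)\,s^{-p-1}ds\ge c\,|b|^p\max(|h|,\tau)^{\eta-1}.$$
\end{lemma}

\begin{proof}
By scaling and continuity, it is enough to prove that the integral is positive
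when $b=1$ and either $h=0$, $\tau>0$, or $h=1$, $\tau\ge0$. The first case is
clear.

In the second case, $(\RR g)''$ is a positive multiple of
$G(s)=|1+s|^{2\eta}+|1-s|^{2\eta}-2$. This function decreases on $(0,1)$ and then
increases to $+\infty$. So $\RR g$ is first negative and then positive, and it is
enough to treat $\tau=0$. After two integrations by parts, the integral becomes a
positive multiple of
$$\int_0^\infty\frac{G(s)}{s^{2+\eta}}\,ds
=\mathrm{p.v.}\int_\R\frac{|y|^{2\eta}-1}{|y-1|^{2+\eta}}\,dy
=\int_{|y|>1}\frac{(|y|^{2\eta}-1)(1-|y|^{-\eta})}{|y-1|^{2+\eta}}\,dy>0 .$$
In the last equality we changed $y$ into $1/y$ on $\{|y|<1\}$.
\end{proof}

Apply Proposition \ref{select} with $V_0=0$, $\mathcal U=\{0\}$ and a small fixed
scale. By \eqref{easy}, we get a stable potential $V_*$ with
$\|V_*\|_{C^{3,\eta/2}}\le\eps_0/4$ and $DV_*\le1$. We fix it and write
$X_*=X_{V_*}$. By Lemma \ref{recur}(1), there is $c_*>0$ such that
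\begin{equation}\label{align}
|\dot x-X_*(x)|\le C\|V-V_*\|_\infty^{c_*}\quad\text{along all $V$-orbits, }V\in\VV .
\end{equation}
So we know in advance the direction of the orbits of all nearby potentials.

\begin{prop}\label{wells}
Fix $m\ge3$, and let $R=2^{-j_0^2}$ with $j_0$ a large integer. Assume that
$$\|V_0\|_{C^{3,\eta/2}}\le\eps_0/2,\qquad\|V_0-V_*\|_\infty\le R^{1/m},\qquad DV_0\le m .$$
Then there is an $R$-stable pair $(V,\nu)$ with the following properties.
\begin{enumerate}
\item $\|V-V_0\|_\infty\le R^3$, $D(V-V_0)\le1$, and $\|V-V_0\|_{C^{3,\eta/2}}=o(1)$
as $R\to0$.
\item If $R^m\le\gamma\le R^{3/\eta}$, every $x\in\MM_V$ with
$\nu(B(x,\gamma))\ge\gamma^{2-3\eta}$ is $\gamma$-good.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{The potential.} The function
$K(h)=\int_{|\zeta|\ge1}\cos(\zeta h)|\zeta|^{-1-\vartheta}d\zeta$ is positive
definite and bounded in $C^2$. It differs by an entire function from
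$$\int_\R\big(\cos\zeta h-1+\zeta^2h^2/2\big)|\zeta|^{-1-\vartheta}d\zeta
=c_\vartheta|h|^\vartheta,\qquad c_\vartheta>0 .$$
For $j_0\le j\le mj_0$, let $R_j=2^{-j^2}$ and $\Lambda_j=R_j/R_{j+1}=2^{2j+1}$.
Note that $\Lambda_j=R^{-o(1)}$. Let $K_j=K*\beta_j*\beta_j$, where $\beta_j$ is a
standard even nonnegative mollifier at scale $1/\Lambda_j$.

Let $q$ run through a maximal $R_j$-separated subset of $M$, and $\omega$ through
an orthonormal basis of a hyperplane of $\R^N$ orthogonal to $X_*(q)$. For each
triple $(j,q,\omega)$, set
$$\chi(x)=\varphi\Big(\frac{x-q}{4R_j}\Big),\qquad
\langle\theta,\theta'\rangle=\iint K_j\Big(\frac{\omega\cdot(x-y)}{R_j}\Big)d\theta(x)\,d\theta'(y).$$
This bilinear form is nonnegative. For a probability measure $\theta$ on
$\overline B(q,4R_j)$, let
$$U_\theta(x)=\chi(x)\big(\langle\theta,\theta\rangle-2\langle\delta_x,\theta\rangle\big).$$
We apply Proposition \ref{select} to the family of functions
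$$U=\sum_jj^{-2}U_j,\qquad U_j=R_j^p\sum_{q,\omega}U_{\theta(j,q,\omega)},$$
where the measures $\theta(j,q,\omega)$ are chosen freely. The supports have bounded
overlap, so $\|U_j\|_{C^l}\le CR_j^pR_{j+1}^{-l}$. This gives the two norm estimates
in (1), and in particular $V\in\VV$.

If $\int\chi\,d\nu>0$, let $\theta_\nu=\chi\nu/\int\chi\,d\nu$. Then
$$\int U_\theta\,d\nu=\Big(\int\chi\,d\nu\Big)
\big(\langle\theta-\theta_\nu,\theta-\theta_\nu\rangle-\langle\theta_\nu,\theta_\nu\rangle\big).$$
Since $U$ minimizes $\int U\,d\nu$, the difference $\theta-\theta_\nu$ is in the kernel
of the form. So $U_\theta=U_{\theta_\nu}$, and we may take $\theta=\theta_\nu$.

\textbf{Each scale is bounded above.} We claim that for unit $\xi$ and
$\tau\le R_j$,
\begin{equation}\label{band}
D_\tau U_j(x,\xi)\le C-c\sum_{q,\omega}\chi(x)\,|\omega\cdot\xi|^p
\int\Big(\frac{|\omega\cdot(x-y)|+R_{j+1}+\tau}{R_j}\Big)^{\eta-1}d\theta(y),
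\end{equation}
and that $D_\tau U_j\le C$ for $\tau\ge R_j$.

Let $f(s)=R_j^{-p}U_j(\exp_xR_js\xi)$, so that
$D_\tau U_j=\int_{\tau/R_j}^\infty\RR f(s)s^{-p-1}ds$. As $f$ and $f''(0)$ are
bounded, the range $s\ge1$ contributes $O(1)$. For $|s|\le1$ we may replace the
geodesic by the straight line $x+R_js\xi$. Indeed, this changes $f$ by at most
$CR_j\Lambda_j^5\le1$ in $C^4$.

Only boundedly many pairs $(q,\omega)$ are then involved. Up to a function bounded
in $C^4$, each of them contributes to $f$ an average of functions
$-2c_\vartheta\tilde\chi g$. Here $\tilde\chi(s)=\chi(x+R_js\xi)$ and
$g(s)=|h+(\omega\cdot\xi)s|^\vartheta$. The number $h$ is bounded and lies within
$2/\Lambda_j$ of $\omega\cdot(x-y)/R_j$, where $y$ has law $\theta$.

Now $g$ is a polynomial of degree two up to $O(|s|^\vartheta)$. Hence
$(\tilde\chi-\tilde\chi(0))g$ is a polynomial of degree three up to
$O(|s|^{\vartheta+1})$, and
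$$\RR(\tilde\chi g)(s)=\chi(x)\,\RR g(s)+O(s^{\vartheta+1}).$$
The error contributes $O(1)$, because $\vartheta+1>p$. Moreover
$\int_1^\infty|\RR g|s^{-p-1}ds\le C$. So \eqref{band} follows from Lemma
\ref{oned}.

In particular $DU\le C\sum_{j\ge j_0}j^{-2}$. Together with \eqref{easy}, applied to
the $V_\rho$, this completes the proof of (1).

\textbf{One scale is very negative.} Let $x$ and $\gamma$ be as in (2), and set
$M_j=\nu(B(x,5R_j))$. Let $J$ be the largest integer with $R_J\ge\gamma$. Then
$j_0<J\le mj_0$ and $R_J=\gamma^{1-o(1)}$. There is $j\in[j_0,J)$ such that
$$M_{j+1}\ge\Lambda_j^{-2+2\eta}M_j .$$
Otherwise we would have $\gamma^{2-3\eta}\le M_J\le(R_J/R)^{2-2\eta}$, which is
incompatible with $\gamma\le R^{3/\eta}$.

For this $j$, choose $q$ with $|x-q|\le R_j$. By \eqref{align}, the velocities of the
$V$-orbits in $B(q,2R_j)$ are within $1/\Lambda_j$ of $X_*(q)$. Flowing
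$\MM_V\cap B(x,5R_{j+1})$ for times up to $cR_j$, we therefore find $c\Lambda_j$
disjoint copies of this set, each of measure $M_{j+1}$. They lie in $B(q,2R_j)$, and
their points $y$ satisfy $|\omega\cdot(x-y)|\le CR_{j+1}$ for all $\omega$. As
$\int\chi\,d\nu\le CM_j$, their union has $\theta$-measure at least
$c\Lambda_jM_{j+1}/M_j$.

If $\xi\perp X_V(x)$ is a unit vector, then $\sum_\omega|\omega\cdot\xi|^p\ge c$. For
$\tau\le\gamma\le R_{j+1}$, \eqref{band} thus gives
$$D_\tau U_j(x,\xi)\le C-c\Lambda_j^{2-\eta}M_{j+1}/M_j\le C-c\Lambda_j^\eta .$$
Hence $D_\tau V(x,\xi)\le m+1-cj^{-2}2^{2\eta j}$. This is at most $-K_0$ for $j_0$
large.
\end{proof}

\section{From stiffness to a closed orbit}\label{sec:closed}

Let $C_2=8C_1+8$. A cycle is \emph{sharp of order $T$} if its duration is at most
$T$ and its cost is at most $T^{-C_2}$. We say that $(V,\nu)$ is \emph{stiff at
duration $n$} if the piece of $V$-orbit of duration $n$ issued from a $\nu$-random
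point is $n^{-2+\eta}$-stiff with probability at least $1/2$.

\begin{lemma}\label{sharp}
Let $(V,\nu)$ be $R$-stable. Assume that there is a sharp cycle of order $T$ and that
$\gamma=T^{-2}\le R$. Then $\nu(B(x,\gamma))\ge\gamma^{5/3}$ for all $x\in\MM_V$.
\end{lemma}

\begin{proof}
Let $\mu$ be the measure of the cycle and $\rho=\gamma/6$. The error term in (S1) is
$o(\rho^{4C_1})$. By Lemma \ref{recur}(2), $\mu$ must charge $B(x,3\rho)$. So
$\mu(B(x,4\rho))\ge c\rho/T$, and (S1) gives $\nu(B(x,6\rho))\ge c\gamma^{3/2}$.
\end{proof}

\begin{lemma}\label{stiffsharp}
Fix $b\ge2$. Let $(V,\nu)$ be $R$-stable and stiff at duration $n$, where $n$ is large
and $n^b\ge1/R$. Then there is a sharp cycle of some order $T\in[n^b,n^{C_3b}]$.
\end{lemma}

\begin{proof}
Suppose there is none of order $n^b$. Then no $V$-orbit has an $r$-return within
time $n^b$, where $r=n^{-bC_2}$. Let $\rho=r^2$ and $\delta=\rho^{d+4}$. Partition $M$
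into $C\delta^{-d}$ cells of diameter at most $\delta$.

Let $x,x'$ be two $\nu$-random pieces of orbit of duration $n$, with the same initial
cell and the same final cell, and independent given these cells. By Lemma
\ref{closing}, we can move the endpoints of $x'$ to those of $x$ at cost
$C\delta^2$. By Lemma \ref{bubble}, with probability $1-o(1)$ one of $x,x'$ lies in
the $4\rho$-neighborhood of the other.

As there are no $r$-returns, this neighborhood is contained in an embedded tube.
In that tube \eqref{lip} applies, and it gives $|x(t)-x'(t)|\le Cn\rho$ for all $t$.
So the orbit of $x'$ has the form $x_Z$, with $\|z\|_\infty\le Cn\rho$ and with a time
lag less than $1$. If moreover $x$ is stiff, Lemma \ref{contract} shows that $x'$
passes within $\delta'=\exp(-n^{\eta/3})$ of $x(n/2)$, at some time in
$[n/2-1,n/2+1]$.

All this happens with probability at least $1/3$. The pairs of cells of probability
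less than $c\delta^{2d}$ have total probability at most $1/10$. So for some $x$, the
set of $x'$ with the last property has measure at least $c\delta^{2d}$. By Poincar\'e
recurrence for the time $3$ map, some $V$-orbit has a $2\delta'$-return within time
$T=C\delta^{-2d}$. The resulting cycle is sharp of order $T$.
\end{proof}

\begin{prop}\label{periodic}
Let $(V,\nu)$ be $R$-stable. If all points of $\MM_V$ are $\gamma$-good for some
$\gamma>0$, then $\MM_V$ contains a closed orbit.
\end{prop}

\begin{proof}
Suppose it does not. In this proof constants may depend on $V$.

\textbf{A symbolic model.} By Lemma \ref{criterion}, $(V,\nu)$ is stiff at all large
durations. By Lemmas \ref{stiffsharp} and \ref{sharp}, there are arbitrarily small
$\rho$ such that all $\rho$-balls centered on $\MM_V$ have measure at least
$\rho^{5/3}$. Flow boxes are bi-Lipschitz. So the intersection of $\MM_V$ with a small
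transversal disc is covered by $C\rho^{-2/3}$ balls of radius $C\rho$. It has zero
length, hence it is totally disconnected.

We can therefore find finitely many compact sets, each open in such an intersection,
whose union $\Sigma$ meets every orbit of $\MM_V$. We make them disjoint by removing
from each a small open and closed neighborhood of its intersection with the previous
ones. The return map $f:\Sigma\to\Sigma$ is a bi-Lipschitz homeomorphism without
periodic points. The measure $\nu$ induces an invariant probability $\nu_\Sigma$.

Choose a duration for which Lemmas \ref{criterion} and \ref{contract} give a
contraction by $1/2$. Partition $\Sigma$ into finitely many open and closed sets of
sufficiently small diameter, which we call letters. Iterating the contraction, we get
\begin{equation}\label{exp}
|q-q'|\le Ce^{-c\ell}\quad\text{if $f^tq$ and $f^tq'$ have the same letter for }|t|\le\ell .
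\end{equation}
A \emph{$\delta$-chain} is a sequence in $\Sigma$ with $|f(q_t)-q_{t+1}|\le\delta$. By
Lemma \ref{closing}, it defines a curve through the $q_t$ that costs $C\delta^2$ per
step. Let $\delta_T>0$ be the least $\delta$ for which there is a periodic
$\delta$-chain of period at most $T$.

\textbf{Periodic chains are long.} We claim that
\begin{equation}\label{girth}
\delta_T\ge\exp(-T^{2/3})\quad\text{for large }T .
\end{equation}
Suppose that $\delta=\delta_T\le\exp(-\sqrt T)$. Let $P$ be an optimal chain, of period
$T'\le T$, and let $\rho=\delta^{0.64}$. Short pieces of orbit issued from points of
$\Sigma\setminus P^\rho$ stay at distance $c\rho$ from the cycle defined by $P$. So (S1)
gives
$$\nu_\Sigma(\Sigma\setminus P^\rho)\le C\rho^{-k}\delta^2+O(\rho^\infty)\le\delta^{1/20}.$$
Hence some orbit of $f$ stays in $P^\rho$ for $\delta^{-1/30}$ steps.

If the $T'$ points of $P$ were $C\rho$-separated, with $C$ large, this orbit would
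follow them in order. Its letters would have period $T'$. By \eqref{exp}, its middle
point $q$ would satisfy $|f^{T'}q-q|<\delta$, contradicting the definition of
$\delta_T$. So two points of $P$ are within $C\rho$ of each other. Then $P$ splits into
two periodic $C\rho$-chains, and one has period at most $T/2$. We have shown that for
large $T$
$$|\log\delta_T|\le\max\big\{\sqrt T,\ (|\log\delta_{T/2}|+C)/0.64\big\}.$$
Since $\log_2(1/0.64)<2/3$, this implies \eqref{girth}.

\textbf{The entropy of words is bounded.} Let $h_\ell$ be the Shannon entropy of the
words of length $\ell$ under $\nu_\Sigma$. Consider the stationary Markov chain on these
words whose transitions are given by the frequencies of words of length $\ell+1$. Let
$\mathbf w=(w_0,\dots,w_n)$ be a path of this chain, with $n=\lceil\ell^{5/4}\rceil$. Let
$\mathbf w'$ be a copy with the same $(w_0,w_n)$, independent of $\mathbf w$ given this
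pair.

Assign to each word a point of $\Sigma$ that has this word centered at time $0$. By
\eqref{exp}, our two paths become $\delta$-chains $(q_t)$ and $(q'_t)$, with
$\delta=Ce^{-c\ell}$. By \eqref{girth}, $\delta_n\ge\exp(-C\ell^{5/6})$, so $\delta$ is
smaller than any power of $\delta_n$. In particular the points of each chain are
$c\delta_n$-separated.

Apply Lemma \ref{bubble} with $\rho=\delta_n^2$. Outside an event of probability at most
$1/n$, and up to exchanging the chains, each $q_t$ is within $C\rho$ of some
$q'_{j(t)}$. Since $q_0=q'_0$, separation gives $j(t)=t$ by induction. Then the letters
agree, so $\mathbf w=\mathbf w'$.

By Fano's inequality, the entropy of $\mathbf w$ given $\mathbf w'$ is at most $C$. This
is also its entropy given $(w_0,w_n)$. Therefore
$$h_\ell+n(h_{\ell+1}-h_\ell)\le2h_\ell+C,\qquad\text{and so}\qquad
h_{\ell+1}+C\le(1+\ell^{-5/4})(h_\ell+C).$$
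Thus $h_\ell$ is bounded, and for every $\ell$ some word of length $\ell$ has measure at
least $c$. By \eqref{exp}, $\nu_\Sigma$ has an atom. This atom is a periodic point,
which is absurd.
\end{proof}

We summarize the section as follows.

\begin{cor}\label{forbid}
Fix $b\ge2/\eta$. Let $m$ be large in terms of $b$ and $d$, and then let $R$ be small.
Under \eqref{H}, a pair $(V,\nu)$ given by Proposition \ref{wells}
\begin{enumerate}
\item has no sharp cycle of order $T\in[R^{-2/\eta},R^{-b}]$;
\item is stiff at no duration $n\in[R^{-1/b},R^{-b}]$.
\end{enumerate}
\end{cor}

\begin{proof}
If (1) fails, all points of $\MM_V$ are $T^{-2}$-good, by Lemma \ref{sharp} and
Proposition \ref{wells}. Proposition \ref{periodic} then contradicts \eqref{H}. If (2)
fails, Lemma \ref{stiffsharp} with the exponent $2b/\eta$ shows that (1) fails for a
larger $b$.
\end{proof}

\section{The density result}\label{sec:proof}

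Let $(V,\nu)$ be given by Proposition \ref{wells} with $V_0=V_*$. We write $S=S_V$ and
$T_0=R^{-3C_2/\eta}$. All scales and durations used below lie between powers of $R$
whose exponents depend only on $d$. This fixes $b$ in Corollary \ref{forbid}, and then
$m$. Finally we take $R$ small. We distinguish two cases, according to whether the
following holds:
\begin{equation}\label{G}
\text{for all $T\in[T_0,T_0^2]$, every cycle of duration at most $T$ costs more than }T^{-8/3}.
\tag{G}
\end{equation}

\subsection{When there is a short and cheap cycle}

\begin{prop}\label{caseA}
Assumption \eqref{H} implies \eqref{G}.
\end{prop}

\begin{proof}
Consider a cycle that violates \eqref{G} for some $T$. Its duration exceeds
$T^{1/C_2}$, by Corollary \ref{forbid}(1). Replacing $T$ by this duration, we have
$R^{-3/\eta}\le T\le T_0^2$, and the measure $\mu$ of the cycle satisfies
$e_V(\mu)\le T^{-11/3}$.

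Let $\rho=T^{-1-4\eta}$ and $\gamma=5K\rho$, where $K\ge1$ is a Lipschitz constant of the
flow of $X_V$ for times in $[-1,1]$. At scale $\rho$, the error term in (S1) is at most
$T^{-0.65}$. We claim that the set
$$B=\{x\in\MM_V:\ \nu(B(x,5\rho))<\gamma^{2-3\eta}\}$$
has measure at most $CT^{-0.65}$.

For the points at distance more than $2\rho$ from the cycle, this is (S1). Among the
other points of $B$, choose a maximal $\rho$-separated family $x_1,\dots,x_l$. The balls
$B(x_i,3\rho)$ have bounded overlap, and each has $\mu$-measure at least $c\rho/T$. So
(S1) gives
$$cl\rho/T\le2l\gamma^{2-3\eta}+T^{-0.65}.$$
As $\gamma^{2-3\eta}=o(\rho/T)$, we get $l\gamma^{2-3\eta}\le T^{-0.65}$. This proves the
claim.

If $x\in\MM_V$ is not $\gamma$-good, then $\nu(B(x,\gamma))<\gamma^{2-3\eta}$. By invariance
of $\nu$, the orbit of $x$ then stays in $B$ for a unit of time. Let $n=T^{0.63}$. It
follows that, with probability at least $1-(n+1)\nu(B)=1-o(1)$, a piece of orbit of
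duration $n$ consists of $\gamma$-good points. Finally
$$\gamma^{p-2}n^{2/p-1}\ge T^{-1.22}\ge n^{-2+\eta}.$$
By Lemma \ref{criterion}, $(V,\nu)$ is stiff at duration $n$. This contradicts Corollary
\ref{forbid}(2).
\end{proof}

\subsection{Random potentials}
We now assume \eqref{G} and set
$$r=T_0^{-2},\qquad r'=r^{8/11},\qquad n=r^{-3/4+\eta},\qquad
\ell=r'^{-3/4+\eta},\qquad a=r^k .$$
We first construct potentials, at the scales $r$ and $r'$, that take independent values
on thin tubes along the flow. Three small constants $t_1,\eps_1,s_0$ will be chosen, in
this order and independently of $R$.

Call a $C^1$ curve \emph{regular} if its speed is in $[v_0,1/v_0]$ and
$|\dot x-X_*(x)|\le\eps_1$. By \eqref{align}, the orbits of all potentials in $\VV$ that are
uniformly close to $V_*$ are regular. Let $Y(x)$ be the projection of $X_V(x)$ on the
closed ball of radius $\eps_1$ around $X_*(x)$. This field is uniformly Lipschitz. By
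\eqref{fenchel}, $\int|\dot x-Y(x)|^2dt\le CS(x)$ for regular curves.

Let $D_i\subset\R^{d-1}$ be the ball of radius $i$. Choose finitely many charts
$(s,y)\in(-c,c)\times D_5$ in which $ds(X_*)\ge c$, such that every regular curve crosses
one of the discs $\{0\}\times D_1$ in each time interval of length $t_1$. A
\emph{crossing} is a passage through a disc $\{0\}\times D_4$. Two crossings of the same
disc by a regular curve are at least $t_*$ apart in time. By Lemma \ref{closing} and
\eqref{G}, the following holds for any fixed $K$, for $(\rho,T)=(r,n+4)$ and for
$(\rho,T)=(r',\ell)$:
\begin{equation}\label{sep}
\parbox{0.82\textwidth}{if a regular curve on $[0,T]$ costs at most $\rho^2$, its crossings
of a given disc at times in $[1,T-1]$ are $K\rho$-separated.}
\end{equation}

Fix a smooth compactly supported $\chi\ge0$ on $\R^{d-1}$ such that
\begin{equation}\label{spline}
\sum_{i\in\mathbb Z^{d-1}}\chi(y-i)=1,\qquad\sum_{i\in\mathbb Z^{d-1}}i\,\chi(y-i)=y .
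\end{equation}
A mollified product of hat functions will do. Fix also a smooth $\psi\ge0$ of integral
$1$, supported in $[-s_0,s_0]$.

For $\rho\in\{r,r'\}$, an index $i$ consists of a chart and a point
$y_i\in\rho\mathbb Z^{d-1}$. We require $y_i\in D_2$ if $\rho=r$, and $y_i\in D_3$ if
$\rho=r'$. Write the trajectory of $Y$ through $(0,y)$ as a graph $s\mapsto\zeta(s,y)$. Let
$\zeta_i$ be a mollification of $\zeta(\cdot,y_i)$ at scale $\rho$, so that
$|\zeta_i-\zeta(\cdot,y_i)|\le C\rho^2$. Set
$$W_i(s,y)=\psi(s)\,\chi\Big(\frac{y-\zeta_i(s)}\rho\Big).$$
These functions have bounded overlap and $\|W_i\|_{C^l}\le C\rho^{-l}$. We let
$W=\sum g_iW_i$ at scale $r$ and $W'=\sum g'_iW_i$ at scale $r'$, with independent standard
Gaussian coefficients. For vectors indexed by $i$, $|\cdot|$ is the Euclidean norm and
$|\cdot|_\infty$ the sup norm.

Let $P_\rho(y)$ be the vector of the integrals of the $W_i$ of one chart along the
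trajectory of $Y$ through $(0,y)$. Its nonzero coordinates have $|y_i-y|\le C\rho$. The map
$y\mapsto\zeta(s,y)-y$ is $C|s|$-Lipschitz. So the $i$-th coordinate equals
$\chi((y-y_i)/\rho)/ds(Y(0,y_i))$, up to an error bounded by $Cs_0$ and with Lipschitz
constant at most $Cs_0/\rho$, where $C$ does not depend on $s_0$. For small $s_0$,
\eqref{spline} then gives
\begin{equation}\label{bilip}
\begin{aligned}
|P_r(y)|&\le C,&|P_r(y)-P_r(y')|&\le C|y-y'|/r,\\
|P_{r'}(y)|&\ge c,&|P_{r'}(y)-P_{r'}(y')|&\ge c\min(1,|y-y'|/r')\quad\text{if }y\in D_{5/2}.
\end{aligned}
\end{equation}
Moreover $P_r$ vanishes outside $D_{5/2}$.

For a regular curve $x$ on $[0,\ell]$, let $\Gamma_\rho(x)$ be the sum of the $P_\rho(y)$
over its crossings at times in $[1,\ell-1]$. Near each crossing, Gronwall's lemma compares
$x$ with a trajectory of $Y$. This gives, for all $A>0$,
\begin{equation}\label{skel}
\begin{aligned}
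A\Big|\int_xW-g\cdot\Gamma_r(x)\Big|&\le CA|g|_\infty\Big(1+\frac1r\int|\dot x-Y|\,dt\Big)\\
&\le\frac{S(x)}4+CA|g|_\infty+C\ell\Big(\frac{A|g|_\infty}r\Big)^2 .
\end{aligned}
\end{equation}
The same holds with $W',g',r'$ in place of $W,g,r$.

Let $\mathcal C$ be the set of regular curves on $[0,\ell]$ of cost at most $r'^2$. There is
a constant $K_1$ such that, for $x,x'\in\mathcal C$,
\begin{equation}\label{metric}
|\Gamma_r(x)|\le C\sqrt\ell,\qquad
|\Gamma_r(x)-\Gamma_r(x')|\le K_1\frac{r'}r\,|\Gamma_{r'}(x)-\Gamma_{r'}(x')| .
\end{equation}
Indeed, pair a crossing of $x$ with a crossing of the same disc by $x'$ when they are
within $Cr'$ of each other. By \eqref{sep}, a crossing has at most one partner. Distinct
pairs and unpaired crossings involve disjoint sets of coordinates, at both scales. So
\eqref{metric} follows from \eqref{bilip}.

\subsection{The gain from a random potential}
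For a potential $U$, let
$$\GG(U)=c(V-U)-c(V)=\max_{\mu\text{ closed}}\Big(\int U\,d\mu-e_V(\mu)\Big).$$
This is a convex function of $U$. The next lemma says that a random potential of height
$a$ changes the critical value by much less than $a$.

\begin{lemma}\label{gain}
We have $\E\,\GG(2aW)\le a\,r^{3/11-\eta}$.
\end{lemma}

\begin{proof}
Let $A=2a$, $A'=4K_1Ar'/r$ and $\Theta=\log(1/r)$. We compare $AW$ with the coarser
potential $A'W'$. For the latter, (S2) gives
$\GG(A'W')\le A'\int W'd\nu+CA'^2|g'|_\infty^2r'^{-k}$. Hence
$$G':=\E\,\GG(A'W')\le C\Theta A'^2r'^{-k}\le C\Theta\,a\,r^{3/11}.$$
The Ma\~n\'e potential of $L+V-A'W'$ from a fixed point is a critical subsolution.
Subtracting $u_V$ from it, we get a random function $v$, with Lipschitz constant at most
$C(1+|g'|_\infty)$, such that
\begin{equation}\label{subs}
A'\int_xW'-S(x)\le\ell\,\GG(A'W')+v(x(0))-v(x(\ell))
\end{equation}
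for all curves $x$ on $[0,\ell]$. Let $\bar v=\E v$ and
$$I(x)=\tfrac14\big(\ell G'+\bar v(x(0))-\bar v(x(\ell))\big),\qquad
\mathcal E=C\Theta^2\big(A'+\ell A^2/r^2\big).$$

Split $\mathcal C$ into at most $r^{-C}$ classes $\mathcal C_j$, in each of which the
endpoints vary by at most $r^{10}$. Let
$$F_j=\sup_{x\in\mathcal C_j}\big(A\,g\cdot\Gamma_r(x)-S(x)/2\big).$$
The Sudakov--Fernique inequality says that, of two Gaussian families with the same means,
the one with larger increments in $L^2$ has the larger expected supremum, see
\cite{Vi,Ch}. We use it with \eqref{metric}, and then apply \eqref{skel} at scale $r'$ and
\eqref{subs}. For every $x\in\mathcal C_j$ we obtain
$$\E F_j\le\E\sup_{x'\in\mathcal C_j}\Big(\frac{A'}4\,g'\cdot\Gamma_{r'}(x')-\frac{S(x')}2\Big)
\le I(x)+\mathcal E .$$
By \eqref{metric}, $F_j$ is a $CA\sqrt\ell$-Lipschitz function of $g$. By Gaussian
concentration, $\Xi=\max_j(F_j-\E F_j)_+$ satisfies $\E\,\Xi\le CA\sqrt{\ell\Theta}$.

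Assume that $|g|_\infty\le\Theta$. We claim that every regular curve on $[0,\ell]$ satisfies
\begin{equation}\label{window}
A\int_xW-S(x)\le I(x)+\Xi+2\mathcal E .
\end{equation}
For $x\in\mathcal C$, this follows from the above and \eqref{skel}. Otherwise
$S(x)>r'^2$, which is much larger than $\ell A\Theta$. Then the left-hand side is at most
$-S(x)/4$, and the expectation of \eqref{subs} shows that $-S(x)/4\le I(x)$.

The potential $V-AW$ is in $\VV$ and its orbits are regular. Integrate \eqref{window} with
respect to one of its Mather measures. The terms in $\bar v$ cancel by invariance, so
$\ell\,\GG(AW)\le\ell G'/4+\Xi+2\mathcal E$. Since always $\GG(AW)\le CA|g|_\infty$, the
event $|g|_\infty>\Theta$ contributes $O(r^\infty)$ to the expectation. Altogether
$$\E\,\GG(AW)\le C\Theta^2a\Big(r^{3/11}+\frac1{\sqrt\ell}+\frac{r'}{r\ell}+r\Big)
\le a\,r^{3/11-\eta}.\qedhere$$
\end{proof}

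\subsection{Pinning}
Orbits that are not stiff could slide and profit from the random potential. The last
lemma shows that few of them can do so. Let $R'=R^{i^2}$, where $i$ is the least integer
such that $R'\le r^{10}$.

\begin{prop}\label{pinning}
Under \eqref{G}, there is a pair $(V',\nu')$, given by Proposition \ref{wells} at the scale
$R'$, that is stiff at duration $n$.
\end{prop}

\begin{proof}
\textbf{Choice of the potential.} Let $\kappa=r^{10}$, and let
$\widetilde W=\sum\tilde g_iW_i$ be an independent copy of $W$. The function
$G(A)=\E\,\GG(AW)$ is convex and nonnegative. So
$$\E\big[\GG(aW+\kappa a\widetilde W)-\GG(aW)\big]
=G\big(a\sqrt{1+\kappa^2}\big)-G(a)\le\kappa^2G(2a).$$
Given $W$, the conditional expectation of the bracket is nonnegative by Jensen's
inequality. By Lemma \ref{gain}, we can fix $W$, with $|g|_\infty\le\log(1/r)$, for which
it is at most $3\kappa^2ar^{3/11-\eta}$.

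Since $k>p$, \eqref{easy} shows that $V_0=V-aW$ satisfies the hypotheses of Proposition
\ref{wells} at the scale $R'$. Let $(V',\nu')$ be the resulting pair. Then
$\|V'-V_0\|_\infty\le r^{30}$. Put
$$U=\kappa a\Big(\widetilde W-\int\widetilde W\,d\nu'\Big),\qquad\GG'(U)=c(V'-U)-c(V')\ge0 .$$
The constant that we subtracted has mean zero, so
\begin{equation}\label{resp}
\E\,\GG'(U)\le4\kappa^2a\,r^{3/11-\eta}.
\end{equation}

Let $x$ be a $\nu'$-random $V'$-orbit. We have $e_V(\nu')\le2\|V'-V\|_\infty\le r^3$. So, with
probability $1-o(1)$,
\begin{equation}\label{cheap}
S(x|_{[-2,n+2]})\le r^{2+\eta}.
\end{equation}
Let $\lambda=n^{-2+\eta}$. Let $\mathcal B$ be the event that \eqref{cheap} holds and that
$x|_{[0,n]}$ is not $\lambda$-stiff for $V'$. We have to show that $\nu'(\mathcal B)=o(1)$.

\textbf{Sliding changes the integral of $U$.} For $x\in\mathcal B$, choose a tame field $Z$
with $\|z\|_{L^2}=1$ and $Q(Z)<\lambda$. This can be done measurably, using a countable dense
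family of tame fields. Let $\eps=\kappa a/(r\lambda)$, so that $\eps\le r^{10}$. The curve
$x_{\eps Z}$ has the same endpoints as $x|_{[0,n]}$, and
$$S_{V'}(x_{\eps Z})\le\tfrac12\lambda\eps^2+C\eps^3\le\lambda\eps^2 .$$
Its duration is $n+O(\eps\sqrt n)$. Hence
$\int_{x_{\eps Z}}U-\int_xU=\kappa a\,\tilde g\cdot J$, where
$$J=\eps J^0+O(\eps^2r^{-2}+\eps\sqrt n),\qquad J_i^0=\int_0^n\big(D_xW_i(z)+\sigma W_i(x)\big)dt .$$

We claim that $|J^0|\ge c/r$. Let $t_j\in[0,n]$ be the time of a crossing at a point
$y\in D_1$. By \eqref{sep}, the coordinates of this chart with $|y_i-y|\le Cr$ receive
contributions from this passage only. By \eqref{cheap}, during the passage $x$ is within
$o(r)$ of the trajectory of $Y$ through $(0,y)$. So the argument of $\chi$ in $W_i(x)$ is
$(y-y_i)/r+O(s_0)$. Moreover $z$, extended by zero, varies by $O(s_0w(t_j))$, while
$\zeta_i'$ and $\dot x$ vary by $O(s_0)$. Therefore, for small $r$,
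$$r\,ds(\dot x(t_j))\,J_i^0=\nabla\chi\Big(\frac{y-y_i}r\Big)\cdot\hat z+O\big(s_0w(t_j)\big).$$
Here $\hat z$ is the projection of $z(t_j)$ on the disc along $Y$, and $|\hat z|\ge c|z(t_j)|$.
Differentiating \eqref{spline} shows that the main terms form a vector of norm at least
$c|\hat z|$. Summing over these crossings, we get
$$r^2|J^0|^2\ge c\sum_j|z(t_j)|^2-Cs_0^2\sum_jw(t_j)^2,$$
with constants independent of $s_0$. The times $t_j$ are $t_1$-dense, so
$$1=\|z\|_{L^2}^2\le C't_1\sum_j|z(t_j)|^2+C't_1^2\|w\|_{L^2}^2$$
with a numerical constant $C'$. As $\|w\|_{L^2}\le C_0$, this gives $\sum|z(t_j)|^2\ge c$ for
small $t_1$. Also $\sum w(t_j)^2\le C$. The claim follows for small $s_0$, and with it
$|J|\ge c\eps/r$.

\textbf{Few orbits can slide.} Given $\widetilde W$, replace $x|_{[0,n]}$ by $x_{\eps Z}$
whenever $x\in\mathcal B$ and $\kappa a\,\tilde g\cdot J>\lambda\eps^2$. The endpoints are
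unchanged. So the expected occupation measure of the new curve is a multiple of a closed
measure, of mass at most $2n$. Since $\int U\,d\nu'=0$, we get
$$\int_{\mathcal B}\big(\kappa a\,\tilde g\cdot J-\lambda\eps^2\big)_+d\nu'\le2n\,\GG'(U).$$
For fixed $x\in\mathcal B$, the centered Gaussian variable $\kappa a\,\tilde g\cdot J$ has
standard deviation at least $c\kappa a\eps/r=c\lambda\eps^2$. So the integrand has
expectation at least $c\lambda\eps^2=c\kappa^2a^2/(r^2\lambda)$. By \eqref{resp},
$$\nu'(\mathcal B)\le C\,n\lambda\,r^{2-k+3/11-\eta}\le C\,r^{3/4-8/11-5\eta}=C\,r^{1/44-5\eta},$$
which tends to $0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Assume \eqref{H}. Then \eqref{G} holds by Proposition \ref{caseA}, and Proposition
\ref{pinning} contradicts Corollary \ref{forbid}(2) at the scale $R'$. So \eqref{H} fails for
every $\eps_0>0$.

By Lemma \ref{last}, $\OO$ contains potentials of arbitrarily small $C^{3,\eta/2}$ norm. As
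$\OO$ is open in $C^2(M)$, we may mollify them and get smooth ones. Applying this to $L+V$ for
each smooth $V$ shows that $\OO\cap C^3(M)$ is dense in $C^3(M)$. It is open there because
$\OO$ is open in $C^2(M)$.
\end{proof}

\section{Back to the discounted equations}\label{sec:disc}

Let $\alpha\ge0$ be continuous on $M$, and consider
\begin{equation}\label{HJ}
\lambda\alpha(x)u(x)+H(x,D_xu)-V(x)=c(V),\qquad x\in M .
\end{equation}
We denote by $h$ the Peierls barrier of $L+V$.

\begin{cor}
For $V$ in an open and dense subset of $C^3(M)$, there is a closed orbit $\gamma$, of some
period $T>0$, with the following properties.
\begin{enumerate}
\item If $\alpha>0$ on $\gamma$, then \eqref{HJ} has a unique viscosity solution $u_\lambda$
for each $\lambda>0$. As $\lambda\to0$, it converges uniformly to
$$u_0(x)=\frac{\int_0^T\alpha(\gamma(t))\,h(\gamma(t),x)\,dt}{\int_0^T\alpha(\gamma(t))\,dt}.$$
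\item If $\alpha\equiv1$, then $\|u_\lambda-u_0\|_\infty=O(\lambda)$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $V\in\OO\cap C^3(M)$, and let $\gamma$ be its Aubry set. It carries the only Mather
measure. It is proved in \cite{Z} that, if $\alpha$ is positive on the Aubry set, then
$u_\lambda$ exists, is unique, and converges to
$\min_\mu\int\alpha(y)h(y,\cdot)\,d\mu/\int\alpha\,d\mu$. The minimum is over Mather measures,
and (1) follows. By \cite[Corollary 1.2]{Ni}, the rate is linear when $\alpha\equiv1$ and the
Aubry set is a single hyperbolic closed orbit. This gives (2).
\end{proof}

\end{document}
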